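# Embedded minimal disks; the lowest sheet

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper gives a short proof of the two theorems of Colding and Minicozzi, [CM4], on embedded minimal disks in $\mathbf R^3$. It uses only the standard facts stated in Appendix A, and none of their structure theory. The two theorems are the following.

**Theorem 0.1.** *Let $\Sigma_i\subset B_{R_i}$ be embedded minimal disks with $\partial\Sigma_i\subset\partial B_{R_i}$ and $R_i\to\infty$. Suppose that $\sup_{B_1\cap\Sigma_i}|A|^2\to\infty$. After a rotation, there are a subsequence $\Sigma_j$ and a Lipschitz curve $\mathcal S:\mathbf R\to\mathbf R^3$ with these properties:*

1. *$x_3(\mathcal S(t))=t$.*
2. *Away from $\mathcal S$, the disk $\Sigma_j$ is made of exactly two multi-valued graphs, and these spiral together.*
3. *$\Sigma_j\setminus\mathcal S$ converges to the foliation by horizontal planes in $C^\alpha$, for every $0<\alpha<1$.*
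4. *$\sup_{B_r(\mathcal S(t))\cap\Sigma_j}|A|^2\to\infty$ for every $t$ and every $r>0$.*

As in [CM4], statements 2 and 3 refer to a compact subset of $\mathbf R^3\setminus\mathcal S$ and to large $j$. The model is a sequence of helicoids whose pitch tends to zero.

**Theorem 0.2.** *There is an $\epsilon>0$ with the following property. If $\Sigma\subset B_{2r_0}\cap\{x_3>0\}$ is an embedded minimal disk with $\partial\Sigma\subset\partial B_{2r_0}$, then $|A|^2\le r_0^{-2}$ on each component of $B_{r_0}\cap\Sigma$ that meets $B_{\epsilon r_0}$.*

This is the one-sided curvature estimate. Small catenoids show that it fails for annuli.

The original proof finds a multi-valued graph near a point of large curvature, [CM2], and extends it outward, [CM1]. It then finds further points of large curvature, [CM3], and stacks the resulting graphs using two kinds of blow up points, [CM4]. Theorem 0.1 also needs [CM6]. We know of no other proof, and the recent account in [CM9] still refers to this one.

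Our starting point is a special case of Theorem 0.2 that can be proved directly. Unless stated otherwise, $\Sigma$ is a compact embedded minimal surface whose components are disks. It is *proper in* $U$ if $\partial\Sigma\cap U=\emptyset$. Let $\Pi$ be the projection to $\mathbf R^2=\{x_3=0\}$, and let $D_r(m)$ denote a disk in that plane.

**Theorem 0.3.** *There are $\epsilon_1,C>0$ as follows. Let $\Sigma\subset\{x_3>0\}$ be proper in $B_r(q)$, where $q$ is the lowest point of $\Sigma$ on a vertical line and $x_3(q)\le\epsilon_1r$. Then the lowest points of $\Sigma$ over $D_{r/2}(\Pi q)$ form the graph of a smooth function $u$ with $|\nabla u|\le Cu/r$.*

Here is the outline. The lower envelope of a minimal surface is almost superharmonic. Embeddedness gives a closed curve in the lowest layer, and this curve bounds in $\Sigma$. Hence the envelope is almost harmonic, and Theorem 0.3 follows by iteration.

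Applied above and below a stable surface, Theorem 0.3 shows that two neighboring sheets remain graphs until they join. They can join at only one place, so they wind around that place at every larger scale. To prove Theorem 0.2 we apply this once, at a lowest point where the slope is too large. Theorem 0.1 then follows mostly from a topological observation: three sheets that converge together cannot be joined at two places.

Several ideas are borrowed.

- Stable surfaces between sheets, the sublinear growth of the separation, and the cone property come from [CM1]–[CM4].
- The counting in Lemma I.2.1 shortens an argument in [CM2].
- Bounding flux by short curves, as in Section I.4, is the idea of [CM6].
- Lemma III.2.1 is a version of an estimate in [CM7], proved here by Morrey's energy method.
- The descending spiral in Section III.3 is like the argument for Lemma 1.3 of [MeRo].
- The improvement of flatness follows De Giorgi and Savin, [Sa].
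- The barrier in Lemma II.1.2 is of Serrin's type, [Se], and the choice of a lowest point is Ekeland's device, [Ek].

We write $\mathcal B_s(x)$ for an intrinsic ball and $\Sigma_{x,s}$ for the component of $B_s(x)\cap\Sigma$ containing $x$. The scale on which two points are joined is
$$d(x,y)=\inf\{s: y\in\Sigma_{x,s}\}.$$
The letters $c,C$ denote positive constants that may change from line to line. Parts II and III do not depend on Part I.

# Part I. The proof of Theorem 0.1 assuming Theorem 0.2

Call a sequence $\Sigma_j$ *admissible* if each $\Sigma_j$ is an embedded minimal disk in a ball, with boundary in the boundary of that ball, and each compact set lies in these balls for large $j$.

A diagonal argument over rational balls gives a subsequence and a closed set $\mathcal S$ such that $\sup|A|\to\infty$ on every ball centered on $\mathcal S$, while $|A|$ is locally uniformly bounded off $\mathcal S$. By (A5) we may assume that $\Sigma_j$ converges to a lamination $\mathcal L$ of $\mathbf R^3\setminus\mathcal S$. We always take such a subsequence. Further subsequences do not change $\mathcal S$ or $\mathcal L$.

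## I.1. Three sheets

**Lemma I.1.1.** *There are $\epsilon_0,C>0$ as follows. Let $x\in\Sigma$ and let $\Sigma$ be proper in $B_r(x)$. Suppose that either*

*(a) $|A|\le1/r$ on $\mathcal B_r(x)$, or*

*(b) some $y\in\Sigma$ has $|x-y|\le\epsilon_0r$ and $d(x,y)\ge r$.*

*Then $|A|\le C/r$ on all of $\Sigma\cap B_{2\epsilon_0r}(x)$.*

*Proof.* There is a graph of radius $cr$ and curvature at most $C/r$ that passes within $\epsilon_0r$ of $x$ and that $\Sigma$ does not cross. In case (a) it is part of $\Sigma$. In case (b) it is part of the stable disk given by (A3).

So, for small $\sigma$, each component of $\Sigma\cap B_{\sigma r}(x)$ lies on one side of a plane passing within $C(\sigma^2+\epsilon_0)r$ of $x$. Choose $\sigma$ small, then choose $\epsilon_0$, and apply Theorem 0.2. ∎

In particular, if a whole plane is a leaf of $\mathcal L$, then $\mathcal S=\emptyset$ and all leaves are planes.

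**Lemma I.1.2.** *Let $Y\subset\Sigma$ consist of two disjoint finite trees and three disjoint arcs from one to the other. For one of these arcs, every component of $\Sigma\setminus Y$ adjacent to its interior lies in the convex hull of $Y$.*

*Proof.* Collapsing each tree to a point gives a theta graph in a disk. Two of its arcs enclose the third. Now use (A1). ∎

**Proposition I.1.3.** *Suppose that three distinct sheets of $\Sigma_j$ converge to a piece of a leaf $\Lambda$. Then $\Lambda$ is a plane, or a plane punctured at a point $z\in\mathcal S$. If $x_j,y_j$ lie on distinct sheets and converge to $m\in\Lambda$, then $d(x_j,y_j)\to|m-z|$, where the limit is $\infty$ if there is no puncture.*

*Proof.* The three sheets can be followed along any compact path in $\Lambda$. If $m'\in\Lambda$ is within $\epsilon_0\varrho$ of $\mathcal S$, then Lemma I.1.1(b) shows that the sheets over $m'$ are joined within distance $\varrho$ for large $j$.

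A divergent path of finite length in $\Lambda$ ends on $\mathcal S$. We claim that only one endpoint occurs. Otherwise there is a simple curve $\gamma$ in $\Lambda$ with distinct ends $a,b\in\mathcal S$. Its three lifts are joined near $a$ and near $b$ by trees as small as we like. Lemma I.1.2 then shows, in the limit, that each interior point $m$ of $\gamma$ has a neighborhood in $\Lambda$ lying in the convex hull of $\gamma$.

This is impossible if $\gamma$ is straight. If it is not, take for $m$ an extreme point of the hull other than $a,b$. By the maximum principle, $\Lambda$ is a flat disk near $m$, so $m$ is not extreme. This proves the claim.

The normalized difference of two sheets converges to a positive Jacobi field on the universal cover of $\Lambda$. By (A4), $\Lambda$ is a plane or a punctured plane.

Finally, the sheets through $x_j,y_j$ are disjoint graphs over any disk about $m$ of radius less than $|m-z|$. They are joined by following them along the segment toward $z$. This gives the limit of $d(x_j,y_j)$. ∎

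It follows that the area of $\Sigma_j$ is bounded on any compact subset of $\mathbf R^3\setminus\mathcal S$ that meets no plane or punctured plane leaf.

For $x\in\Sigma$, let $x^+$ and $x^-$ be the nearest points of $\Sigma$ on the two sides of $x$ along the normal line, when these exist. Put
$$w(x)=|x^+-x^-|,\qquad d(x)=\max\{d(x,x^+),\,d(x,x^-)\}.$$

**Lemma I.1.4.** *The following holds for all small $\tau>0$. Let $\Sigma$ be an embedded minimal disk in a ball containing $B_{d(x)/\tau}(x)$, with boundary in the boundary of that ball. Suppose that $w(x)\le\tau d(x)$, and let $\lambda$ be $4$ or $1/4$. Then there is $y\in\Sigma$ with*
$$w(y)\le2w(x),\qquad \tfrac45\lambda\, d(x)\le d(y)\le\tfrac65\lambda\, d(x),$$
*and with $y,y^\pm$ within intrinsic distance $4d(x)$ of $x,x^\pm$, respectively.*

*Proof.* Otherwise there is an admissible sequence of counterexamples with $x_j=0$, $d(x_j)=1$ and $w(x_j)\to0$. By Lemma I.1.1, $0\notin\mathcal S$. By Proposition I.1.3, the leaf through $0$ is a plane punctured at a point $z$ with $|z|=1$.

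The normalized difference of the two outer sheets converges to a positive harmonic function on the universal cover of the leaf. This cover is conformally $\mathbf C$, so the function is constant.

Follow the three sheets along the ray from $z$ through $0$ until the distance to $z$ is $\lambda$. They remain consecutive, and the resulting point has all the stated properties for large $j$. This is a contradiction. ∎

Fix such a $\tau$ with $10\tau\le\epsilon_0$. Take it so small that, by Lemma I.1.1, all sheets meeting $[x^-,x^+]$ are uniformly transverse to this segment whenever $w(x)\le10\tau d(x)$.

## I.2. The plane through a singular point

**Lemma I.2.1.** *If $p\in\mathcal S$, then along a subsequence there are $x_j\in\Sigma_j$ with $x_j\to p$, $d(x_j)\to0$ and $w(x_j)/d(x_j)\to0$.*

*Proof.* The usual blow up at points tending to $p$ gives, as an intrinsic limit, a complete nonflat immersed minimal surface $N$ with $|A|\le2$. It is simply connected, because intrinsic balls in $\Sigma_j$ are disks by Gauss–Bonnet.

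We claim that for each $\sigma>0$ there are $s>0$ and three points of $N$, within $\sigma s$ of one another in $\mathbf R^3$, whose intrinsic $s$-balls are disjoint and have $|A|\le1/s$.

Suppose first that the area of $\mathcal B_\rho\subset N$ is not $O(\rho^3)$. Apply the pigeonhole principle to a maximal intrinsically $1$-separated set. This gives the claim with $s=1/2$.

Otherwise, let $L(\rho)$ be the length of $\partial\mathcal B_\rho$. Then
$$L'(\rho)=2\pi+\tfrac12\int_{\mathcal B_\rho}|A|^2,$$
so $L$ is convex, and the area bound gives $L(\rho)=O(\rho^2)$. If $N$ had finite total curvature, its only end would have multiplicity one, since the $\Sigma_j$ are embedded. Then $N$ would be flat by (A6). So $L(\rho)/\rho\to\infty$.

There are arbitrarily large $\rho$ with $L(5\rho)\le26L(\rho)$. For these, with $n=\lfloor L(\rho)/\rho\rfloor$, convexity gives
$$\int_{\mathcal B_{4\rho}}|A|^2\le Cn.$$

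Take $n$ radial geodesics spaced at least $\rho$ apart along $\partial\mathcal B_\rho$. On each take $k$ points, spaced $\rho/k$ apart, between the radii $2\rho$ and $3\rho$. The $nk$ balls of radius $\rho/(2k)$ about these points are disjoint, since radial projection onto $\partial\mathcal B_\rho$ from outside does not increase length.

For a large fixed $k$, at least $n$ of these balls have total curvature small enough for (A6). They therefore have $|A|\le 1/s$ on the concentric balls of radius $s=\rho/(4k)$. Since $n\to\infty$, three of their centers are within $o(\rho)$ of one another. This proves the claim.

Transfer the three balls to the rescaled $\Sigma_j$. By Lemma I.1.1(a), all nearby sheets are graphs of radius $cs$. So a point on the middle one of the three sheets has $w\le C\sigma s$ and $d\ge cs$. Let $\sigma\to0$ slowly and return to the original scale. We get $x_j\to p$ with $w(x_j)\to0$ and $w(x_j)/d(x_j)\to0$. Finally, $d(x_j)\to0$ by Lemma I.1.1(b), since $p\in\mathcal S$. ∎

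**Corollary I.2.2.** *There is a $\delta>0$ such that, after a rotation, the following holds for every $p\in\mathcal S$. The punctured plane $\{x_3=p_3\}\setminus\{p\}$ is a leaf. The region $\{|x_3-p_3|\le2\delta|\Pi(x-p)|\}\setminus\{p\}$ misses $\mathcal S$, and in it the leaves are locally graphs of functions $u$ with*
$$|\Pi(x-p)|\,|\nabla u|\le|u-p_3|/100.\tag{I.2.3}$$

*Proof.* Fix $\varrho>0$. Starting from the points in Lemma I.2.1, apply Lemma I.1.4 with $\lambda=4$ until $d\in[\varrho,5\varrho]$. The ratio $w/d$ decreases at each step, and the total distance traveled is at most $C\varrho$. By Lemma I.1.1 and Proposition I.1.3, some leaf is a plane punctured at a point $z$ with $|z-p|\le C\varrho$.

Distinct leaves are disjoint, so all punctured plane leaves are parallel. Rotate them to be horizontal. Lemma I.1.1(a) gives $|A|\le C/|x-z|$ on the region $|x_3-z_3|\le c|\Pi(x-z)|$. Letting $\varrho\to0$ gives the plane through $p$ and the same bound about $p$.

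For (I.2.3), say $p=0$, and consider a point of a leaf with $0<u\le2\delta\rho$, where $\rho=|\Pi x|$. By the Harnack inequality, $u$ continues as a positive solution over a disk in the $(\log\rho,\theta)$-plane whose radius tends to infinity as $\delta\to0$. Positive harmonic functions on the plane are constant, so compactness gives (I.2.3) for small $\delta$. The case $u<0$ is the same. ∎

## I.3. The two spirals and the short curves

In this section $0\in\mathcal S$, and the coordinates are those of Corollary I.2.2.

**Proposition I.3.1.** *Fix $\rho>0$ and let $Z=\{|\Pi x|=\rho,\ |x_3|\le\delta\rho\}$. For large $j$, the set $\Sigma_j\cap Z$ lies in exactly two curves over the circle. Each spirals from below $Z$ to above $Z$. They alternate on vertical lines and have opposite normals.*

*Proof.* On the cylinder of twice the height, $\Sigma_j$ consists of graphs $u(\theta)$ with $|u'|\le|u|/100+o(1)$.

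A curve through a point converging to $\{x_3=0\}$ cannot close up after one turn. If it did, it would bound a graph by (A1), and Lemma I.1.1(a) would give $0\notin\mathcal S$. By embeddedness its turns are monotone in height, and by compactness it leaves this cylinder through both top and bottom. Every other curve meeting $Z$ is trapped between its turns and spirals along with it.

Since $\Sigma_j$ separates its ball, consecutive sheets have opposite normals. So there are at least two spirals.

Let $J$ be the vertical segment over $(\rho,0)$ with heights in $[\delta\rho/2,\delta\rho]$. Every spiral meets $J$. We claim that there are $e>0$ and $R$ such that, for large $j$, all of $\Sigma_j\cap J$ lies in one component of $\Sigma_j\cap B_R\cap\{x_3>e\}$.

If not, (A3) gives stable disks $\Gamma_j$ meeting $J$ in half-balls that exhaust $\{x_3>0\}$. By (A2) they have a limit $\Gamma$ through a point of $J$. A path of finite length in $\Gamma$ cannot end on $\{x_3=0\}\setminus\{0\}$. Indeed, the spirals give leaves at arbitrarily small positive heights over each point of this punctured plane, and $\Gamma$ does not cross leaves. By (A4), $\Gamma$ is a horizontal plane. But then the spirals cross $\Gamma_j$. This proves the claim, and the same holds for the reflection of $J$ in $\{x_3=0\}$.

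Suppose that there are three spirals. We may take $R>2\rho$. The spirals are joined by one tree in $B_R\cap\{x_3>e\}$ and by another in $B_R\cap\{x_3<-e\}$. Apply Lemma I.1.2. On the enclosed spiral take a point of height zero, and follow $\Sigma_j$ radially outward from it. This path stays at height $o(1)$, so it misses $Y$, and it leaves $B_R$. This contradicts Lemma I.1.2. ∎

**Lemma I.3.2.** *If $x_j\in\Sigma_j$ converge to a point $x\neq0$ of $\{x_3=0\}$, then the intrinsic distances from $x_j$ to $x_j^\pm$ are bounded.*

*Proof.* It is enough to bound them along a subsequence of any given subsequence. Arbitrarily many turns of the spirals converge to the plane. Hence $w(x_j)\to0$, and $d(x_j)\to|x|$ by Proposition I.1.3.

Apply Lemma I.1.4 with $\lambda=1/4$ for as long as $w\le\tau d$. This stops, because $w$ has a positive lower bound on the fixed surface $\Sigma_j$. After moving each of the three points a bounded distance, we reach $y_j$ with
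$$\tau d(y_j)<w(y_j)\le10\tau d(y_j).$$

Translate $y_j$ to the origin and rescale so that $d(y_j)=1$. It suffices to bound the distances from $y_j$ to $y_j^\pm$ in this new admissible sequence. Let $\mathcal S'$ be its singular set, and let $E$ be the union of the planes through points of $\mathcal S'$ given by Corollary I.2.2. The cone property in that corollary makes $E$ closed.

No leaf is a whole plane, since that would force $d(y_j)\to\infty$. So both curvature and area are locally bounded off $E$. It therefore suffices to join the three points within a fixed compact subset of $\mathbf R^3\setminus E$. If $\mathcal S'=\emptyset$, this follows from $d(y_j)=1$.

Otherwise, rotate so that $E$ is horizontal. The segments $[y_j^-,y_j^+]$ converge to a segment $I$ of positive length that misses $\mathcal S'$ and is transverse to the leaves. Each plane in $E$ is a limit of arbitrarily many consecutive sheets. If one met $I$, all three points would converge to it and $I$ would be a point. So $I$ lies in an open slab, possibly unbounded, that is a component of $\mathbf R^3\setminus E$.

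Take a cylinder as in Proposition I.3.1, large enough to surround $I$ and to cover its heights. Level sets of $x_3$ on $\Sigma_j$ contain no closed curves. So each of the three points is joined within its level set to one of the two spirals. Each spiral crosses a generic level an odd number of times, so some level arc inside the cylinder joins the two spirals.

Finally, consider two points of one spiral whose heights lie in a fixed compact part of the slab. The arc of the spiral between them stays in a compact part of the slab, since the turns are monotone and leaves do not cross $E$. ∎

## I.4. Proof of Theorem 0.1

**Proposition I.4.1.** *If $\mathcal S\neq\emptyset$, then $\mathcal S$ meets every horizontal plane.*

*Proof.* The set $x_3(\mathcal S)$ is closed. If it is not all of $\mathbf R$, we may assume that $0\in\mathcal S$ and that $\mathcal S$ misses a slab $\{0<x_3<t_0\}$. The area of $\Sigma_j$ is locally bounded in this slab.

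Fix $t>0$ small compared with $t_0$ and $\delta$. After a reflection, the two spirals over the unit circle descend as $\theta$ increases. Parametrize them so that at $\theta=0$ they are consecutive, with heights in $[2t,3t]$. They converge to functions $u_1,u_2>0$. These tend to $0$ as $\theta\to\infty$, since otherwise infinitely many sheets would accumulate in the slab.

Put $\rho=|\Pi x|$ and $\xi=\log\rho$. Let $G_i$ be the component containing the $i$-th limit spiral of the part of its leaf in $\{\rho\ge1,\ 0<x_3<\delta\rho\}$. By (I.2.3), moving radially outward never leaves $G_i$. This motion pushes any path in $G_i$ into a single spiral over a large circle. Hence $G_i$ is the graph of a function $u_i$ over a domain in the half-plane $\{(\xi,\theta):\xi\ge0\}$, and $u_i=\delta e^\xi$ on the relative boundary of this domain.

By embeddedness, $u_i$ decreases under $\theta\mapsto\theta+2\pi$. With derivatives taken in $(\xi,\theta)$, we have $|\nabla u_i|\le u_i/100$ and
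$$\operatorname{div}(a_i\nabla u_i)=0,\qquad a_i=(1+e^{-2\xi}|\nabla u_i|^2)^{-1/2}.$$

By Lemma I.3.2 and a diagonal argument, there are $C,\theta_0$ with the following property. For each $\theta\ge\theta_0$ and all large $j$, the two points with parameter $\theta$ are joined in $\Sigma_j$ by a curve of length at most $C$. Two such curves and the two spiral arcs between them form a loop, across which $x_3$ has zero flux. The spirals have opposite normals and are traversed in opposite directions, so their fluxes add. Therefore
$$\sup_{T>0}\Big|\int_0^T(a_1\partial_\xi u_1+a_2\partial_\xi u_2)(0,\theta)\,d\theta\Big|<\infty.\tag{I.4.2}$$

Extend $\psi_i=(t-u_i)^+$ by zero to the half-plane, and set $a_i=1$ off the domain of $u_i$. Then $\psi_i$ is a Lipschitz subsolution. So every Lipschitz $\Phi\ge0$ with bounded support satisfies
$$\int a_i\nabla\psi_i\cdot\nabla\Phi\le\int_{\{\xi=0,\ u_i<t\}}\Phi\,a_i\,\partial_\xi u_i\,d\theta.\tag{I.4.3}$$

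Write $(\xi,\theta)=(s\sin\alpha,-s\cos\alpha)$ with $0\le\alpha\le\pi$. Then $\psi_i=0$ where $s\le1$ and where $\alpha=0$, while $\psi_i(s,\pi)\to t$ as $s\to\infty$. Take $\Phi=\alpha\chi(s)$ with $\chi=(1-\log s/\log T)^+$ for $s\ge1$, and extend $\Phi$ suitably over $s\le 1$. We get
$$\int\nabla\psi_i\cdot\nabla\Phi=\int_1^T\psi_i(s,\pi)\chi\,\frac{ds}s-\frac1{\log T}\int_0^\pi\alpha\,\psi_i(T,\alpha)\,d\alpha=\Big(\frac t2+o(1)\Big)\log T.$$

Where $\psi_i>0$ we have $(1-a_i)|\nabla\psi_i|\le t^3e^{-2\xi}$ and $|\nabla\Phi|\le C/s$. Inserting $a_i$ thus changes the integral by at most $Ct^3\log T$, with $C$ absolute. For small $t$, the left side of (I.4.3) tends to $+\infty$ with $T$.

Since $\chi$ is monotone, (I.4.2) shows that the sum of the two right sides stays bounded. This is a contradiction. ∎

*Proof of Theorem 0.1.* By hypothesis $\mathcal S\ne\emptyset$. Corollary I.2.2 and Proposition I.4.1 show that $\mathcal S$ meets each horizontal plane exactly once and is a Lipschitz graph over the $x_3$-axis. They also show that $\mathcal L$ consists of all the punctured horizontal planes. This gives 1 and 3, and 4 holds by the definition of $\mathcal S$.

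For 2, fix a compact $K\subset\mathbf R^3\setminus\mathcal S$ and a much larger cylinder as in Proposition I.3.1. From a point of $\Sigma_j\cap K$ at height $t$, follow $\Sigma_j$ over the ray pointing away from $\Pi\mathcal S(t)$. For large $j$ this path is almost horizontal and reaches one of the two spirals.

So $\Sigma_j\cap K$ lies in the two multi-valued graphs that continue the spirals. They are distinct because their normals are opposite, and for the same reason they alternate on vertical lines. ∎

# Part II. The lowest sheet

## II.1. Barriers

A *piece* is a compact subset $T$ of a minimal surface, and $\partial T$ is its boundary in that surface. Suppose that $\Delta\phi>0$ on a compact planar set and that $h>0$ is small. Then the graph of $h\phi$ is a strict subsolution of the minimal surface equation. So $x_3-h\phi\circ\Pi$ has no interior local minimum on a piece lying over that set. The corresponding statement holds for maxima when $\Delta\phi<0$.

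**Lemma II.1.1.** *Let $T_j\subset\{x_3\ge0\}$ be pieces and let $h_j\to0$. Suppose that $x_3/h_j\to\infty$ uniformly on the part of $\partial T_j$ over an open disk $D$. After dividing heights by $h_j$ and passing to a subsequence, the $T_j$ converge over $D$ to a relatively closed set. Its lower envelope $v$ is superharmonic or identically $+\infty$.*

*Proof.* The function $v$ is lower semicontinuous. A strict local minimum of $v-\phi$ with $\Delta\phi>0$ would give local minima of $x_3-h_j\phi\circ\Pi$ on $T_j$. Hence $v$ satisfies comparison with harmonic functions. ∎

**Lemma II.1.2.** *There is a $c_0>0$ as follows. Let $T\subset\{x_3\ge0\}$ be a piece, let $0<H\le r$, and let $\alpha\subset D_{r/2}$ be a curve of diameter at least $r/10$. Suppose that $x_3\ge H$ on the part of $\partial T$ over $D_r$ and on the part of $T$ over $\alpha$. Then $x_3\ge c_0H$ on the part of $T$ over $D_{r/2}$.*

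*Proof.* Take $r=1$ and a sequence of counterexamples with constants tending to zero. Choose $h_j=o(H_j)$ so that some point of $T_j$ over $D_{1/2}$ has height $o(h_j)$. The function $v$ of Lemma II.1.1 vanishes somewhere in $D_1$, so $v\equiv0$.

Put $s=1/100$ and center the coordinates at a point of $\alpha_j$. The curve leaves the square $[-3s,3s]^2$. After a rotation, a subarc crosses $[-3s,3s]\times[s,3s]$ from bottom to top. Let $O_j$ be the part of $(-4s,5s)\times(s,3s)$ to the right of this arc. For large fixed $k$, the function
$$\phi=\exp\big(k\,[\,5s-x_1-9(x_2-2s)^2/s\,]\big)-1$$
has $\Delta\phi>0$. It is nonpositive on the top, bottom and right sides of the rectangle.

On the part of $T_j$ over the arc, and on the part of $\partial T_j$ over $O_j$, we have $x_3\ge H_j\ge h_j\phi$ for large $j$. Hence $x_3\ge h_j\phi$ on all of $T_j$ over $O_j$. Since $\phi(4s,2s)>0$, this contradicts $v\equiv0$. ∎

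## II.2. A closed curve in the lowest layer

The next lemma is where embeddedness enters the proof of Theorem 0.3.

**Lemma II.2.1.** *There is a $K_1$ as follows. Let $m_i\in\mathbf R^2$ and $f_i\in\mathbf R$, for $i\in\mathbf Z/n$, satisfy $|m_i-m_{i+1}|\le1$ and $|f_i-f_{i+1}|\le1$. Suppose that, for each $i$:*

- *$\Sigma$ is proper in $B_{2K_1}(m_i,f_i)$;*
- *$x_3>f_i$ on the part of $\Sigma$ over $D_{2K_1}(m_i)$;*
- *$\Sigma$ contains a point $y_i$ over $m_i$ of height at most $f_i+3$.*

*Then $\Sigma$ contains a closed curve made of consecutive arcs $\gamma_i\subset B_{K_1}(m_i,f_i)$.*

*Proof.* Fix $K$ with $c_0K>10$, and take $K_1\gg K$. A *roof at $i$* is a continuous graph over $\overline{D_{4K}(m_i)}$ that misses $\Sigma$, has oscillation at most $1$, and has height at most $f_i+10$. Call a component of $\Sigma$ over this disk *central* if it has a point over $D_K(m_i)$.

Let $T,T'$ be central components, each lying under some roof. Then their projections intersect. Indeed, $T'$ reaches the wall of the cylinder, so $\Pi T'$ contains a curve in $D_{2K}(m_i)$ of diameter at least $K/2$. If $\Pi T$ missed this curve, Lemma II.1.2 with $H=r=4K$ would put $T$ above height $f_i+10$ over $D_K(m_i)$.

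It follows that the sets of central components under the various roofs are nested. For if $T$ were under only the first of two roofs and $T'$ under only the second, then over a common point each roof would be below the other. These sets are finite, so if any is nonempty there is a smallest nonempty one.

We can therefore choose $z_i\in\Sigma$ over $D_K(m_i)$, of height at most $f_i+4$, such that
$$z_i\text{ lies under every roof at }i\text{ that has a central component under it.}\tag{II.2.2}$$
Namely, take $z_i=y_i$ if $y_i$ has this property. Otherwise some such roof passes under $y_i$, and we take $z_i$ on a member of the smallest nonempty set.

It remains to show that $d(z_i,z_{i+1})\le K_1/2$. If not, (A3) gives a stable disk $\Gamma$ in $B_{K_1/2}(z_i)$ that separates the two points and lies above height $f_i$. By (A2), each point of $\Gamma$ on the segment $[z_i,z_{i+1}]$ lies on a graph in $\Gamma$ over $D_{10K}(m_i)$ with oscillation at most $1$. By parity, one of these graphs separates $z_i$ from $z_{i+1}$. It is a roof both at $i$ and at $i+1$.

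Say $z_i$ is under this graph; the other case is the same. Apply Lemma II.1.2, with $H=r=10K$, to the part of $\Sigma$ under the graph. It shows that this part has a point over $D_K(m_{i+1})$. By (II.2.2), $z_{i+1}$ is also under the graph, a contradiction. ∎

## II.3. Proof of Theorem 0.3

**Proposition II.3.1.** *There are $\epsilon',\sigma\in(0,1/4)$ and $C$ as follows. Let $\Sigma\subset\{x_3>0\}$ be proper in $B_1(q)$, where $q=(0,0,h)\in\Sigma$ and $h\le\epsilon'$. Suppose that a segment making an angle at most $\pi/4$ with the vertical joins $q$ to $\{x_3=0\}$ and meets $\Sigma$ only at $q$. Then $\Sigma\cap B_\sigma(q)$ lies above a plane of slope at most $Ch$ that passes within $\sigma h/2$ of $q$.*

*Proof.* Consider any sequence of such surfaces with $h_j\to0$, and discard their parts outside $B_{9/10}(q_j)$. Lemma II.1.1 gives a superharmonic $v\ge0$ on $D_{3/4}$ with $v(0)\le1$.

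There is an $s\in(1/4,1/2)$ for which $v$ is finite and continuous on $\partial D_s$. To see this, write $v$ on $D_{2/3}$ as a harmonic function plus the logarithmic potential of a finite measure $\mu$. For almost every $s$, the function $\log\big|s-|y|\big|$ is $\mu$-integrable, and dominated convergence applies.

Let $\phi$ be the harmonic function on $D_s$ equal to $v$ on $\partial D_s$. Then $0\le\phi\le v$. We will show that
$$\phi(0)=1.\tag{II.3.2}$$
Granting this, $v\ge1+b\cdot x-C|x|^2$ on $D_{1/8}$, where $|b|\le C$ and $C$ is absolute. Fix $\sigma$ with $2C\sigma\le1/2$. For large $j$, the set $\Sigma_j\cap B_\sigma(q_j)$ lies above the plane $x_3=h_j(1+b\cdot x-2C\sigma^2)$. The proposition follows by contradiction.

Suppose then that $\phi(0)<1$, and fix a small $\gamma>0$. Approximating $\phi$ by a harmonic polynomial, choose a smooth $\psi$ with
$$\Delta\psi<0,\qquad v<\psi<v+\gamma\ \text{ on }\partial D_s,\qquad\psi(0)<\phi(0)+2\gamma.$$
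By lower semicontinuity, there is a closed annulus about $\partial D_s$ over which $\Sigma_j$ lies above $h_j(\psi-2\gamma)$ for large $j$. Let $\mathcal A$ be a thinner such annulus, and put
$$X_j=\mathcal A\cap\Pi\big(\Sigma_j\cap\{x_3\le h_j\psi\}\big).$$

We claim that, for large $j$, every curve in $\mathcal A$ joining its boundary circles meets $X_j$. Otherwise such curves missing $X_j$ pass through points converging to some $m\in\partial D_s$. Put $\beta=(\psi(m)-v(m))/2$. On a small disk about $m$ we have
$$\psi>v(m)+\beta,\qquad v>v(m)-c_0\beta/2.$$
Apply Lemma II.1.2 over this disk, measuring heights from $h_j(v(m)-c_0\beta/2)$, with $H=\beta h_j$. In the limit it gives $v(m)\ge v(m)+c_0\beta/2$. This proves the claim.

Thus $X_j$ separates the boundary circles. So there is a closed polygon that winds around the origin, has vertices $m_i\in X_j$, and has sides of length at most $\gamma h_j$.

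Apply Lemma II.2.1 with $\gamma h_j$ as the unit of length and $f_i=h_j(\psi(m_i)-3\gamma)$. Its hypotheses hold for large $j$, since $h_j\psi$ has gradient $O(h_j)$. We obtain a closed curve in $\Sigma_j$ that stays within $o(1)$ of the polygon in projection and lies under $h_j(\psi+K_1\gamma)$. This curve winds around the line $\ell_j$ containing the given segment.

The curve lies in a disk, so it is contractible in the piece formed by the curve and all that it encloses. This piece must therefore meet $\ell_j$. By the maximum principle, the piece also lies under $h_j(\psi+K_1\gamma)$. So $\Sigma_j$ meets $\ell_j$ at a positive height at most
$$h_j\big(\phi(0)+(K_1+2)\gamma+o(1)\big).$$
For small $\gamma$ this is less than $h_j$, contrary to the assumption on the segment. This proves (II.3.2). ∎

*Proof of Theorem 0.3.* Scale so that $r=1$ and put $h=x_3(q)$. Apply Proposition II.3.1 repeatedly in the balls $B_{\sigma^k}(q)$, each time regarding the last plane found as horizontal and using the vertical segment under $q$.

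The $k$-th plane passes within $2^{-k}\sigma^kh$ of $q$, and the next one is tilted from it by at most $C2^{-k}h$. For small $h$, the angle condition therefore persists. The planes converge to the tangent plane at $q$, whose slope is thus at most $Ch$.

The same argument applies at every lowest point over $D_{1/2}(\Pi q)$ whose height is below a fixed small constant. Let $u$ be the lower envelope of $\Sigma$. Near such a point $u$ is smooth, because $\Sigma$ is compact and embedded, and $|\nabla u|\le Cu$. Since $u$ is lower semicontinuous, integrating along rays shows that it stays below that constant on all of $D_{1/2}(\Pi q)$ when $\epsilon_1$ is small. ∎

# Part III. Neighboring sheets and the proof of Theorem 0.2

## III.1. Following two sheets

Call $x,y\in\Sigma$ *neighbors* if $y$ is the first point of $\Sigma$ vertically below $x$.

**Lemma III.1.1.** *There are $\epsilon_2,c,C>0$ as follows. Let $\Sigma$ be proper in $B_r(x)$, and let $x,y$ be neighbors with $d(x,y)\ge r$. Suppose that $\Sigma_{x,r}\cup\Sigma_{y,r}\subset\{x_3>0\}$ and $x_3(x)\le\epsilon_2r$. Then $\Sigma$ contains graphs through $x$ and $y$ over $D_{cr}(\Pi x)$. They consist of neighbors, and each satisfies $|\nabla u|\le Cu/r$.*

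*Proof.* By (A3) and (A2), some graph over a disk of radius $c'r$ misses $\Sigma$, passes between $x$ and $y$, and has heights in $(0,C\epsilon_2r)$.

In a smaller ball, apply Theorem 0.3 to the components of $\Sigma$ above this graph. Then apply it upside down, relative to the plane $x_3=C\epsilon_2r$, to the components below. This gives two graphs with nothing between them. The gradient bounds follow from (A5). ∎

Now consider surfaces $\Sigma_j$ that are proper in balls $B_{R_j}$, with $R_j\to\infty$, and neighbors $x_j,y_j$ converging to $m_0\in\mathbf R^2$. Assume that $\Sigma_{x_j,R_j/2}$ contains $y_j$ and lies above height $-o(1)$.

Fix $\lambda>0$ and a planar path from $m_0$. For large $j$, Lemma III.1.1 lets us follow both sheets along the path for as long as $d\ge\lambda$, where $d$ is evaluated on the current pair of neighbors. The sheets are graphs over a fixed neighborhood of that part of the path, and they converge to zero. As we follow them, $d$ changes by at most the length traveled plus $o(1)$.

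Call the path *good* if, for some $\lambda$ and all large $j$, we reach its end in this way. If it is not good, let $\lambda\to0$ slowly. Along a subsequence we then reach points of the path at which $d\to0$, with the heights along the way still tending to zero.

**Proposition III.1.2.** *Let $z\ne m_0$, and suppose that each segment $[m_0,m]\subset[m_0,z)$ is good. Suppose also that the sheets can be followed along segments from $m_0$ to points $z_j\to z$, with heights tending to zero and with $d\to0$ at $z_j$. Then both sheets continue as graphs, converging smoothly to zero, over each compact subset of the universal cover of $\mathbf R^2\setminus\{z\}$.*

*Proof.* Let $\gamma$ be a simple, piecewise smooth path that starts at $z$ along $[z,m_0]$. We show that it is good away from $z$. This suffices, since paths that first go straight and then spiral with increasing radius reach every point of the universal cover, and depend continuously on their endpoints.

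If $\gamma$ is not good, truncate it so that $d\to0$ at points $b_j$ converging to its end. Form a loop in $\Sigma_j$ as follows. Go from $z_j$ to $b_j$ on the upper sheet, join the sheets by a curve of diameter $o(1)$, return on the lower sheet, and join them again at $z_j$.

Let $T_j$ consist of this loop together with the points, in the disk containing it, about which it has nonzero winding number. By (A1), the $T_j$ are bounded and their heights tend to zero. Pass to a subsequence so that $\Pi T_j$ converges to a compact set $Y$.

Near an interior point of the initial segment, the loop crosses a fixed disk in the upper sheet exactly once. One half of that disk lies in $T_j$. So $Y$ contains a point off $\gamma$.

The set $\mathbf R^2\setminus\gamma$ is connected and unbounded. Hence there is an open disk $D_\varrho(m)$ that misses $Y$, has a point of $Y$ on its boundary, and has $\overline{D_{4\varrho}(m)}$ disjoint from $\gamma$. Apply Lemma II.1.2 with $H=r=4\varrho$ and $\alpha\subset D_{\varrho/2}(m)$. It shows that $T_j$ has height at least $4c_0\varrho-o(1)$ over $D_{2\varrho}(m)$. This contradicts that the heights tend to zero. ∎

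## III.2. The tilt of a multi-valued graph

For a multi-valued function $u$, put $W(\rho,\theta)=u(\rho,\theta+2\pi)-u(\rho,\theta)$. In this section, gradients and Hessians are Cartesian.

**Lemma III.2.1.** *Let $u$ solve the minimal surface equation near $\{r_1\le\rho\le r_2,\ 0\le\theta\le2\pi\}$, with $|\nabla u|\le1$ and $r_2\ge3r_1$. Suppose that*
$$\rho|\mathrm{Hess}_u|\le\kappa\ \text{ for }\rho=r_1,r_2,\qquad|\nabla W|+\rho|\mathrm{Hess}_W|\le\kappa\,(r_1/\rho)^{1/2}\ \text{ for }\theta=0.$$
*Then $|\nabla u(r_1,0)-\nabla u(r_2,0)|\le C\kappa$, where $C$ is absolute.*

*Proof.* Put $t=\log(\rho/r_1)\in[0,T]$, and let $D$ denote the derivative in $(t,\theta)$. The equation gives $|D\nabla u|^2\le-3\det D\nabla u$. The map
$$F=\nabla u-\frac\theta{2\pi}\nabla W(\rho,0)$$
takes the same values at $\theta=0$ and $\theta=2\pi$, and it satisfies
$$|DF|^2\le-C\det DF+C\kappa^2e^{-t}.$$

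Let $G(t)=\int|DF|^2\,d\theta$ and $a(t)=-\int F_1\,\partial_\theta F_2\,d\theta$. Then $a'=-\int\det DF\,d\theta$, and $|a|\le G$ by Wirtinger's inequality. So, for some $c\in(0,1/2)$,
$$a'+C\kappa^2e^{-t}\ge cG\ge c|a|.$$

We have $|a(0)|+|a(T)|\le C\kappa^2$. Integrating backward from $T$ bounds $a$ above, and integrating forward from $0$ bounds it below. This gives
$$|a(t)|\le C\kappa^2\big(e^{-ct}+e^{-c(T-t)}\big).$$
The same bound then holds for $\int_t^{t+1}G$. Taking square roots and summing, we get $\iint|DF|\le C\kappa$. So the mean of $F$ over circles changes by at most $C\kappa$, and the lemma follows. ∎

## III.3. Proof of Theorem 0.2

**Theorem III.3.1.** *There is a $C$ such that, if $\Sigma\subset\{x_3>0\}$ is proper in $B_r(x)$ and $x\in\Sigma$, then $|\nabla x_3|(x)\le Cx_3(x)/r$.*

*Proof.* Suppose not, and take a sequence of counterexamples with radius $1$. We mostly omit the index $j$, and $a\ll b$ means $a/b\to0$. With $h=x_3(x)$, choose
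$$h\ll\delta\ll\eta\ll|\nabla x_3|(x)\le1.$$

*Step 1: a lowest steep point.* Let $q$ minimize $x_3+\delta|\Pi(\cdot-x)|$ on the set $\{|\nabla x_3|\ge\eta\}$. Then $x_3(q)\le h$ and $|\Pi(q-x)|\le h/\delta\to0$. Translate $q$ to the origin. Now $\Sigma\subset\{x_3>-h\}$ is proper in $B_{1/2}$, we have $|\nabla x_3|(0)\ge\eta$, and
$$|\nabla x_3|<\eta\quad\text{on the part of }\Sigma\text{ in the cone }\ \mathcal C=\{x_3<-\delta|\Pi(\cdot)|\}.$$

It follows that
$$\Sigma_{0,\varrho}\subset\{x_3\ge-5\eta\varrho\}\qquad\text{for }\varrho\le1/8.\tag{III.3.2}$$
Indeed, the sheet through a lower point of $B_\varrho$ can be followed along segments, with slope at most $2\eta$, without leaving $\mathcal C$. It is therefore a graph over all of $\overline{D_\varrho}$, and it misses $0$.

Since $h\ll\eta$, Theorem 0.3 shows that $0$ has a neighbor $y$ below it. Lemma III.1.1 then shows that $r_*=d(0,y)\le Ch/\eta$. Put $s=(h/\eta)^{1/2}$. Then
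$$r_*\ll s\ll1,\qquad h\ll\eta s.$$
By (III.3.2), the half-space assumption of Section III.1 holds after dividing lengths by any scale between $r_*$ and $2s$, provided $R_j\to\infty$ slowly enough.

*Step 2: the first scale.* Divide lengths by $r_*$. Segments from $0$ of length less than $1$ are good. The two sheets cannot be disjoint graphs over a disk about $0$ of radius greater than $1$, since $d(0,y)=1$. So, along a subsequence, Proposition III.1.2 applies with $m_0=0$ and $|z|=1$. Let $u_j$ be the upper sheet.

On any fixed turn, the point over $m$ is joined to $0$ by going around a circle about $z$ and then moving radially. Thus (III.3.2) gives
$$u_j(m)\ge-5\eta(|m|+C),$$
with $C$ independent of the turn. By (A5), a subsequence of $u_j/\eta$ converges smoothly to a harmonic function $u$ on the universal cover of $\mathbf R^2\setminus\{z\}$.

By embeddedness, $W_j$ either vanishes identically or has no zeros. In the second case, $W_j$ divided by its value at one point converges smoothly to $1$, since positive harmonic functions on this cover are constant. So the separation of $u$ is constant. It must be zero, because $u$ is bounded below over a circle.

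Hence $u$ is single-valued. Its Laurent expansion and the lower bound give
$$u(m)=b\cdot m+b_0-\mu\log|m-z|,\qquad|b|\le5,\quad\mu\ge0.\tag{III.3.3}$$
Moreover, $u(0)=0$ and $|\nabla u(0)|\ge1$.

*Step 3: all larger scales.* Return to the original scale. Use polar coordinates about $0$ in which the ray $\theta=0$ points away from $z$. Fix $K_0\ge2$ so that $|u|\le6\rho$ for $\rho\ge K_0$. Let $S\le2s$ be the supremum of the radii to which the two sheets can be followed along this ray, starting from $K_0r_*$, with
$$d\ge\rho/2,\qquad|u_j|\le10\eta\rho.\tag{III.3.4}$$
By Step 2, $S/r_*\to\infty$.

Take any scales $r_*\ll\rho_j\le S/2$ and divide lengths by $\rho_j$. Proposition III.1.2 applies with $m_0=(1,0)$ and with the origin as the puncture. The argument of Step 2 again gives a limit of the form (III.3.3), now with $z=0$. The bound (III.3.4) near $0$ forces $b_0=\mu=0$. So the limit is linear, with slope at most $5$, and the two sheets are disjoint graphs over every disk that avoids $0$.

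Taking $\rho_j=S/2$, we see that (III.3.4) persists up to $2S$. Hence $S=2s$. At the scale $\rho_j=s$, the linear limit is nonnegative because $h\ll\eta s$. So it is zero.

*Step 4: the vector $b$ of Step 2 vanishes.* Fix $K\ge K_0$. Every sequence of scales in $[Kr_*,s]$ has a subsequence covered by Step 2 or Step 3. So, for large $j$, the function $u_j$ is defined on $\{Kr_*\le\rho\le s,\ |\theta|\le3\pi\}$, and $|\nabla u_j|\le1$ there. For the same reason, along $\theta=0$,
$$\rho|\nabla W_j|+\rho^2|\mathrm{Hess}_{W_j}|\le|W_j|/2.$$

Since $W_j(Kr_*,0)=o(\eta r_*)$, integration gives
$$|\nabla W_j|+\rho|\mathrm{Hess}_{W_j}|\le o(\eta)\,(Kr_*/\rho)^{1/2}.$$

Lemma III.2.1 now applies between $Kr_*$ and $s$, with $\kappa=\eta\,(C/K+o(1))$. At the inner radius, $\nabla u_j/\eta$ tends to $b+O(1/K)$. At the outer radius it tends to $0$. Since $K$ is arbitrary, $b=0$.

*Step 5: the contradiction.* At the scale of Step 2 we now have $u=-\mu\log|m-z|$ with $\mu\ge1$. Since $\delta\ll\eta$, any fixed number of turns of $u_j$ over $\partial D_3(z)$ lie in $\mathcal C$ for large $j$.

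Suppose that this curve does not close up after one turn. Follow it in the direction in which it descends. By embeddedness each turn lies below the previous one, so it stays in $\mathcal C$, where $\Sigma$ has small slope. The curve therefore continues forever. This is impossible in a compact embedded surface.

So the curve closes up. By (A1) it bounds a graph in $\Sigma$ over $D_3(z)$. This graph contains $0$, which is reached from the curve along a radius. Since $D_2\subset D_3(z)$, we get $d(0,y)\ge2$. This contradicts $d(0,y)=1$. ∎

*Proof of Theorem 0.2.* By Theorem III.3.1, $|\nabla x_3|\le Cx_3/r_0$ on $\Sigma\cap B_{3r_0/2}$. Start at a point of $\Sigma\cap B_{\epsilon r_0}$ and integrate along rays. For small $\epsilon$, this gives a graph in $\Sigma$ over $D_{5r_0/4}$ with $0<u\le C\epsilon r_0$ and $|\nabla u|\le C\epsilon$.

The graph contains the component of $B_{r_0}\cap\Sigma$ through that point. By (A5), $|A|\le C\epsilon/r_0$ on this component, which proves the theorem for $\epsilon$ small. ∎

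# Appendix A. Standard facts

**(A1) The maximum principle**, [CM8]. A compact subset of a minimal surface lies in the convex hull of its boundary. Hence, if $\Sigma$ is proper in a convex body and transverse to its boundary, the part of $\Sigma$ inside is again a union of disks. A closed curve in $\Sigma$ that is a graph over a circle bounds a graph in $\Sigma$ (Radó).

**(A2) Stable surfaces**, [Sc]. A stable two-sided minimal surface $\Gamma$ satisfies $|A|\le C/\operatorname{dist}(\cdot,\partial\Gamma)$. Suppose also that $\Gamma\subset\{x_3>0\}$, $\operatorname{dist}(x,\partial\Gamma)\ge r$ and $x_3(x)\le cr$. The gradient estimate for the positive harmonic function $x_3$ then shows that $\Gamma$ contains a graph through $x$, over $D_{cr}(\Pi x)$, with gradient at most $Cx_3(x)/r$.

**(A3) Separation.** Let $\Sigma$ be proper in a bounded open convex set $U$, and let $x,y$ lie in different components of $\Sigma\cap U$. Shrink $U$ slightly so that its boundary is smooth and transverse to $\Sigma$, and let $T$ be the component containing $x$. Then there is a stable embedded minimal disk $\Gamma\subset\overline U$, with $\partial\Gamma=\partial T$, whose interior misses $\Sigma$ and which separates $x$ from $y$.

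This is the Meeks–Yau solution, [MeYa], of the Plateau problem in the component of $U\setminus\Sigma$ adjacent to $T$ on the side of $y$. The one exception is that $\Gamma$ may equal $T$. In that case we push it slightly to that side. This is harmless, since we use only estimates on $\Gamma$ and limits of such disks.

**(A4) The stability lemma**, [MPR, Lemma 3.3], [CM5]. Let $\Gamma\subset\mathbf R^3\setminus\{0\}$ be a connected, stable, two-sided immersed minimal surface in which every divergent path of finite length tends to $0$. Then its closure is a plane.

The proof is short. The metric $g/|x|^2$ is complete. Since $\Delta\log|x|\ge0$, stability makes $-\Delta+K$ nonnegative in this metric. By [FcSc], the universal cover is conformally $\mathbf C$. A positive Jacobi field is superharmonic, hence constant, so $A=0$.

**(A5) Graphs and laminations**, [GiTr]. The difference of two disjoint minimal graphs with bounded gradient satisfies the Harnack inequality and scale-invariant interior estimates of every order. The same holds for the height of such a graph above a plane that it does not meet.

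Consider embedded minimal surfaces that are proper in an open set and have locally uniformly bounded curvature. Locally they are unions of disjoint graphs. By the estimates above, linear interpolation between consecutive graphs gives uniformly bi-Lipschitz charts. By Arzelà–Ascoli, a subsequence converges to a minimal lamination in $C^\alpha$ for all $\alpha<1$, and the sheets converge smoothly. This argument is the one in [CM4, Appendix B].

**(A6) Total curvature.** There is an $\epsilon_3>0$ such that, if an intrinsic ball $\mathcal B_{2s}$ in a minimal surface misses the boundary and $\int_{\mathcal B_{2s}}|A|^2\le\epsilon_3$, then $|A|\le1/s$ on $\mathcal B_s$; see [ChSc], [CM8].

Each end of a complete minimal surface of finite total curvature is asymptotically a finite cover of a plane, [JoMe]. If there is just one end and it has multiplicity one, the monotonicity formula shows that the surface is a plane.
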